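\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\BE}{{\mathbb E}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\BR}{{\mathbb R}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\II}{{\mathcal I}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\VV}{{\mathcal V}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{{\mathbf 1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Parabolic SPDEs with nonlinear Dirichlet operators\\ and singular drift}
\author{Claude}
\date{Autonomous unpublished manuscript}
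\maketitle

\begin{abstract}
We prove strong existence, pathwise uniqueness and stability for
parabolic equations with singular drift perturbed by one real Brownian
motion. The leading part is the generator of a conservative Dirichlet
form, which may be nonlinear and degenerate. For all such operators the
drift may be any bounded measurable function. For all linear ones, and
for the $p$-Laplacian with $p\ge2$ in any dimension, it may be a
distribution of regularity $\alpha>-1/2$. Below this exponent stability
fails. For fractional Brownian motion the same holds with the exponent
$1/2-1/(2H)$. The proofs rest on Kato's inequality and the
Cameron--Martin theorem.
\end{abstract}

\section{Introduction}\label{sec1}

This paper is devoted to the strong solvability of stochastic partial
differential equations (SPDEs) of the form
\begin{equation}\label{eq1.1}
du(t)=(A_tu+f(t,x,u))\,dt+dB_t,\qquad u(0)=\varphi,
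\end{equation}
whose drift $f$ is, as a function of $u$, discontinuous or even a
distribution. The noise $B$ is a single real Brownian motion, the same
at every point $x$ of the state space. More generally, it may be a real
fractional Brownian motion with Hurst index $H\in(0,1)$. The $A_t$ are
Dirichlet operators, not necessarily linear, by which we mean that they
satisfy a form of Kato's inequality. This class contains the generators
of (nonsymmetric) Dirichlet forms, local or nonlocal, which were treated
by Klimsiak and Rozkosz \cite{KR}. It also contains the generators of
nonlinear Dirichlet forms, such as
\begin{equation}\label{eq1.2}
\Delta_pu=\operatorname{div}(|\nabla u|^{p-2}\nabla u),\qquad
1\le p<\infty,
\end{equation}
and its fractional counterparts. If $A_t$ is conservative, that is,
unaffected by adding a constant to $u$, then (\ref{eq1.1}) is equivalent
to the following equation for $v=u-B$:
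\begin{equation}\label{eq1.3}
\partial_tv=A_tv+f(t,x,v+B_t),\qquad v_0=\varphi.
\end{equation}
It is (\ref{eq1.3}) that we actually study, and for this equation
conservativeness is not needed.

In \cite{KR} the drift is continuous and monotone in $u$, and these
assumptions give uniqueness with or without noise. We ask whether the
noise can take their place. Let $\CC^\alpha$ be the space of drifts
which, uniformly in $(t,x)$, belong to the Besov space
$B^\alpha_{\infty,\infty}(\BR)$ as functions of $u$, and let
\[
\alpha_H=\frac12-\frac1{2H}.
\]
Our main result, Theorem \ref{th5.1}, gives strong existence, pathwise
uniqueness and continuous dependence on $f$ in each of the following
cases:
\begin{enumerate}
\item[(a)] $A_t$ is arbitrary and $f$ is bounded and measurable;
\item[(b)] $A_t$ is linear and $f\in\CC^\alpha$ with $\alpha>\alpha_H$;
\item[(c)] $A_t$ is nonlinear and ultracontractive, for instance
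$A_t=\Delta_p$ with $p\ge2$, and $f\in\CC^\alpha$ with
$\alpha>\alpha_H$.
\end{enumerate}
In (a) uniqueness holds among all adapted solutions. In (b) and (c), as
is usual for distributional drifts, the notion of solution includes a
regularity condition in time. For Brownian motion $\alpha_H=-1/2$, so $f$
may be the derivative of any H\"older function of order greater than
$1/2$. For every $H$, continuous dependence fails when $\alpha<\alpha_H$
(Proposition \ref{prop6.4}).

The proof has two steps. Let $b$ be a Lipschitz drift, and let
$u^{b,\eps}$ solve the equation with drift $b$ and noise $B_t+\eps t$.
Write $\BE$ for the expectation combined with integration in $x$. In the
first step we show that the small extra drift $\eps$ dominates all the
high frequencies of $f$. More precisely, every solution $u$ of
(\ref{eq1.1}) satisfies, with some $\gamma>0$,
\begin{equation}\label{eq1.4}
\BE(u_t-u^{b,\eps}_t)^++\BE(u^{b,-\eps}_t-u_t)^+
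\le C_\eps\|f-b\|_\alpha^{\gamma}.
\end{equation}
In the second step we observe that $u^{b,\eps}$ increases with $\eps$,
while by the Cameron--Martin theorem its law hardly changes. This gives
\begin{equation}\label{eq1.5}
\BE|u^{b,\eps}_t-u^{b,-\eps}_t|\le C\eps.
\end{equation}
Neither constant depends on the Lipschitz constant of $b$. Hence every
solution is the limit of one and the same sequence of functionals
of $B$.

For ordinary SDEs with bounded measurable drift and Brownian noise,
strong well-posedness goes back to Zvonkin \cite{Zv} and Veretennikov
\cite{Ve}. In dimension one, Bass and Chen \cite{BC} reached
distributions of regularity above $-1/2$. For fractional noise,
Catellier and Gubinelli \cite{CG} obtained uniqueness when
$\alpha>1-1/(2H)$. For $\alpha>\alpha_H$, weak existence is proved in
\cite{GG}. Weak uniqueness in this range, for $H\le1/2$, is due to
Butkovsky and Mytnik \cite{BM}, who also prove pathwise uniqueness for
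scalar equations in a part of the range. The sign drift with $H>1/2$ is
treated in \cite{SM}. For systems driven by Brownian motion, pathwise
uniqueness may fail for every $\alpha<0$ (see \cite{HR}), so the order
structure that we use cannot be dispensed with.

For SPDEs, the theory has mainly been developed for the one-dimensional
heat equation with space-time white noise. Measurable drifts are treated
in \cite{GP,BGP}, and distributional ones in \cite{ABLM,DHL,BM}. The
results for evolution equations in Hilbert spaces \cite{DFPR,ABGS}
concern linear operators and noises which act on all their eigenmodes.
Noises that are constant in space appear in the work of Catellier and
Harang \cite{CH} on the heat equation, and of Bechtold and Wichmann
\cite{BW1,BW2}. The latter papers are the closest to ours. They prove
existence for equations of the type (\ref{eq1.3}), with the
$p$-Laplacian or other monotone operators, when the path $B$ has a
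sufficiently regular local time. We also mention \cite{SY}, where a noise
that is constant in space restores uniqueness for mean curvature flow in
particular configurations.

As far as we know, Theorem \ref{th5.1} is the first uniqueness theorem
for degenerate nonlinear diffusions with Brownian noise and a general
measurable or distributional drift. For linear operators it shows that
the exponent known for one scalar SDE is valid for every Dirichlet
operator, with no assumption on the state space or on heat kernels. The
usual tools are not available here. A one-dimensional noise does not
allow us to remove the drift by Girsanov's theorem, and a nonlinear
operator has no Duhamel formula. Moreover, for $\alpha<1-1/(2H)$ the
drift averaged along $B$ need not be Lipschitz.

The main new ingredient is the inequality behind (\ref{eq1.4}). If $f_j$
is the part of $f$ with frequencies of order $2^j$, and $W=u-\tilde u$ is
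the difference of two solutions, then
\begin{equation}\label{eq1.6}
\BE\,\one_{\{W>k\}}\big(f_j(u)-f_j(\tilde u)\big)
\le C2^{-j\theta}\,\BP(W>k)
\end{equation}
for some $\theta>0$ and all sufficiently small $k\ge0$. The factor
$\BP(W>k)$ is essential. It is exactly the factor with which the extra
drift $\eps$ enters Kato's inequality, so the terms (\ref{eq1.6}) can be
absorbed instead of being fed into Gronwall's lemma.

Several ideas are borrowed. Comparison and change of measure were
combined, in a different way, in \cite{GP}, and the smoothing of the
positive part comes from \cite{YW}. Conditioning on a slightly earlier
time, in order to isolate a Gaussian increment, is the device of
\cite{FP,DR} and of stochastic sewing \cite{Le}. Our class of solutions
is modelled on those of \cite{ABLM,GG,BM}.

We stress that the noise in (\ref{eq1.1}) is additive and that our
drifts do not grow in $u$, so the results of \cite{KR} are not contained
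in ours. We do not know whether ultracontractivity can be omitted in (c),
or whether uniqueness itself fails for all $\alpha<\alpha_H$.

\section{Equations with regular and singular drift}\label{sec2}

In this section we state our hypotheses, prove (\ref{eq1.5}) and define
solutions. The hypotheses on the operators are verified for concrete
classes in Section \ref{sec6}.

\subsection{Dirichlet operators}

Let $(E,\BB,m)$ be a probability space such that $L^2=L^2(E;m)$ is
separable. The norm in $L^q(E;m)$ is denoted by $|\cdot|_q$. We fix
$T>0$, $K\ge1$ and $\varphi\in L^2$. The operators $A_t$ enter only
through the deterministic problem
\begin{equation}\label{eq2.1}
\partial_ty=A_ty+F\quad\mbox{on }(s,T],\qquad y_s=\phi,
\end{equation}
about which we assume the following.
\begin{enumerate}
\item[(H1)] To each $s\in[0,T)$, $\phi\in L^2$ and bounded measurable
$F:[0,T]\times E\to\BR$ there is assigned a function
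$y\in C([s,T];L^2)$ with $y_s=\phi$, called the solution of
(\ref{eq2.1}). For $s<s'<T$, its restriction to $[s',T]$ is the solution
with data $s',y_{s'},F$.
\item[(H2)] Let $y,y'$ be solutions on $[s,T]$ with right-hand sides
$F,F'$, and put $w=y-y'$, $G=F-F'$. If $\Phi:\BR\to[0,\infty)$ is convex,
$\Phi(0)=0$ and $\Phi'$ is Lipschitz, then for $t\in[s,T]$,
\begin{equation}\label{eq2.2}
\int_E\Phi(w_t)\,dm\le\int_E\Phi(w_s)\,dm
+\int_s^t\!\!\int_E\big(K\Phi(w_r)+\Phi'(w_r)G_r\big)\,dm\,dr.
\end{equation}
\end{enumerate}
We call (\ref{eq2.2}) Kato's inequality. Apart from the term with $K$, it
expresses complete accretivity in the sense of \cite{BeC}. If $w$ is
bounded, then (\ref{eq2.2}) also applies to $\Phi(a)=a^q$ with $q$ even,
because $\Phi$ may be modified outside a bounded set.

By $S_{s,t}\phi$ we denote the value at time $t$ of the solution with
$F=0$, and by $\II(F)$ the solution with $s=0$ and $\phi=\varphi$. For
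distributional drifts we will need one of two further conditions.
\begin{enumerate}
\item[(L)] The maps $S_{s,t}$ are linear, and the solution of
(\ref{eq2.1}) is given by $y_t=S_{s,t}\phi+\int_s^tS_{r,t}F_r\,dr$.
\item[(U)] There is $\beta\ge0$ such that for all $s<t$ and
$\phi,\psi\in L^2$,
\[
|S_{s,t}\phi-S_{s,t}\psi|_\infty\le(t-s)+K(t-s)^{-\beta}|\phi-\psi|_2.
\]
\end{enumerate}

Constants $C$ may change from line to line. They may depend on $T,K,\beta$,
on the law of the noise and on the exponents $\alpha,\lambda$ fixed in
Section \ref{sec3}. Any other dependence is indicated.

\begin{lemma}\label{lem2.1}
Let $w,G,\Phi$ be as in \mbox{\rm(H2)}.
\begin{enumerate}
\item[\rm(i)] If $\Phi=0$ on $(-\infty,0]$ and $k,\eps\ge0$, then
\mbox{\rm(\ref{eq2.2})} remains true with $w_r$ replaced by
$w_r-k-\eps(r-s)$ and $G$ by $G-\eps$.
\item[\rm(ii)] For $t\in[s,T]$,
\[
|w_t|_2^2\le C\Big(|w_s|_2^2+\int_s^t|G_r|_2^2\,dr\Big),\qquad
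|w_t|_\infty\le|w_s|_\infty+(t-s)\sup|G|.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Put $k_r=k+\eps(r-s)$ and take a partition $(t_i)$ of $[s,t]$. On
$[t_i,t_{i+1}]$ apply (\ref{eq2.2}) to $\Phi(\cdot-k_{t_i})$, and use
\[
\Phi(w_{t_{i+1}}-k_{t_{i+1}})-\Phi(w_{t_{i+1}}-k_{t_i})
=-\eps\int_{t_i}^{t_{i+1}}\Phi'(w_{t_{i+1}}-k_r)\,dr.
\]
Summing over $i$ and refining the partition gives (i), since $w$ is
continuous in $L^2$. The first bound in (ii) follows from (\ref{eq2.2})
with $\Phi(a)=a^2$ and Gronwall's lemma. For the second, apply (i) to
$\pm w$ with $\Phi(a)=(a^+)^2$, $k=|w_s|_\infty$ and $\eps=\sup|G|$.
\end{proof}

\subsection{The noise and regular drifts}

Let $(\Omega,\FF,(\FF_t),P)$ be a probability space with a complete
filtration. Let $B$ be a nonzero multiple of a real fractional Brownian
motion with Hurst index $H\in(0,1)$.
\begin{enumerate}
\item[(H3)] $B$ is adapted, and for $s<t$ the variable
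$B_t-\BE(B_t|\FF_s)$ is Gaussian, is independent of $\FF_s$ and has
variance at least $K^{-1}(t-s)^{2H}$.
\end{enumerate}
For large $K$ this holds for every $(\FF_t)$-Brownian motion, and for
every $H$ if $(\FF_t)$ is generated by $B$ (see \cite{Pi}). Hypotheses
(H1)--(H3) are in force until the end of Section \ref{sec5}.

The function $\iota(t)=t$ belongs to the Cameron--Martin space of $B$ on
$[0,T]$ (see \cite{NVV}). Thus there is a centred Gaussian variable
$\Gamma$ such that
\begin{equation}\label{eq2.3}
\BE\Psi(B+\eps\iota)
=\BE\big[\Psi(B)\exp(\eps\Gamma-\tfrac12\eps^2\BE\Gamma^2)\big]
\end{equation}
for all $\eps\in\BR$ and all measurable $\Psi:C([0,T])\to[0,\infty)$.

It is convenient to regard random elements of $L^2$ as random variables
on $\Omega\times E$. We set $\BP=P\otimes m$, and write $\BE$ and
$\|\cdot\|_q$ for the corresponding expectation and norms. The symbols
$\BE_s$, $\BP_s$ denote conditioning on $\FF_s\otimes\BB$, so that the
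point $x$ is kept fixed. In contrast, $\BE(\,\cdot\,|\FF_s)$ includes
integration in $x$. We always take jointly measurable versions of
processes. For a function $h=h(t,x,a)$ we abbreviate $h(r,x,u_r(x))$ to
$h(u_r)$.

A measurable function $b:[0,T]\times E\times\BR\to\BR$ is called
\emph{regular} if it is bounded and Lipschitz in $a$, uniformly in
$(t,x)$. Let $b$ be regular and $\omega\in C([0,T])$. By Lemma
\ref{lem2.1}(ii) and Picard iteration, the equation $v=\II(b(v+\omega))$
has a unique solution, which is a continuous nonanticipating functional
of $\omega$. We denote by $v^{b,\eps}$ this solution for
$\omega=B+\eps\iota$, and we put
\[
u^{b,\eps}_t=v^{b,\eps}_t+B_t+\eps t,\qquad
v^b=v^{b,0},\qquad u^b=u^{b,0}.
\]
Observe that $v^{b,\eps}$ is also the solution with noise $B$ and drift
$b(t,x,a+\eps t)$.

\begin{proposition}\label{prop2.2}
If $b$ is regular and $\eps\in[0,1]$, then
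$u^{b,-\eps}\le u^b\le u^{b,\eps}$ and
\[
\|u^{b,\eps}_t-u^{b,-\eps}_t\|_1\le C\eps\|u^b_t-S_{0,t}\varphi\|_2,
\]
where $C$ does not depend on $b$.
\end{proposition}
\begin{proof}
Let $L$ be the Lipschitz constant of $b$ and let
$W_t=u^b_t-u^{b,\eps}_t=v^b_t-v^{b,\eps}_t-\eps t$. By Lemma
\ref{lem2.1}(i), $|W^+_t|_2^2\le(K+2L)\int_0^t|W_r^+|_2^2\,dr$, so
$W\le0$. The other inequality is proved in the same way. Now let
$\Psi(B)=\int_E(u^b_t-S_{0,t}\varphi)\,dm$. By the ordering and
(\ref{eq2.3}), the norm in question equals
\[
\BE\Psi(B+\eps\iota)-\BE\Psi(B-\eps\iota)
=2e^{-\eps^2\BE\Gamma^2/2}\,\BE[\Psi(B)\sinh(\eps\Gamma)].
\]
It remains to apply the Schwarz inequality.
\end{proof}

\subsection{Singular drifts}

Fix an even smooth function $\varrho$ which equals $1$ on $[-1,1]$ and is
supported in $[-2,2]$. Let $f(t,x,\cdot)$ be a family of tempered
distributions on $\BR$. We denote by $f^{(n)}$ the result of applying the
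Fourier multiplier $\varrho(2^{-n}\cdot)$ in the variable $a$, and we set
$f_0=f^{(0)}$ and $f_j=f^{(j)}-f^{(j-1)}$ for $j\ge1$. For $\alpha\le0$,
the space $\CC^\alpha$ consists of those $f$ for which all $f_j$ are
measurable and
\[
\|f\|_\alpha=\sup_{j\ge0}\,2^{j\alpha}\sup_{t,x,a}|f_j(t,x,a)|<\infty.
\]
This norm does not change under translations in $a$, even if they depend
on $(t,x)$. We use the following standard facts (see
\cite[Chapter 2]{BCD}). Every $f^{(n)}$ is regular, and for
$\alpha'<\alpha$,
\begin{equation}\label{eq2.4}
\begin{gathered}
|\partial_af_j|\le C2^{j(1-\alpha)}\|f\|_\alpha,\qquad
\|f^{(n)}\|_\alpha\le C\|f\|_\alpha,\\
\|f-f^{(n)}\|_{\alpha'}\le C2^{-n(\alpha-\alpha')}\|f\|_\alpha.
\end{gathered}
\end{equation}
If $f$ is a bounded measurable function, then $\|f\|_0$ and
$\sup|f^{(n)}|$ are at most $C\sup|f|$. If $f$ is regular, then
$f=\sum_jf_j$, and the series converges absolutely and uniformly.

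Put $\nu=(1+H)/2$. For an adapted $L^2$-valued process $v$ let
\[
R_{s,t}(v)=v_t-S_{s,t}v_s,\qquad
[v]=\sup_{s<t}\,(t-s)^{-\nu}
\big\|(\BE_s|R_{s,t}(v)|^2)^{1/2}\big\|_\infty.
\]
By $\VV$ we denote the set of adapted $v\in C([0,T];L^2(\Omega\times E))$
such that $v_0=\varphi$ and $[v]<\infty$. By Lemma \ref{lem2.1}(ii), if
$F$ is bounded and adapted, then
\begin{equation}\label{eq2.5}
|R_{s,t}(\II(F))|\le(t-s)\sup|F|,
\end{equation}
and so $\II(F)\in\VV$.

\begin{definition}
Let $f\in\CC^\alpha$. A process $u=v+B$ is a \emph{solution with drift
$f$} if $v\in\VV$ and
\[
\lim_{n\to\infty}\,\sup_{t\le T}\|\II(f^{(n)}(u))_t-v_t\|_2=0.
\]
It is \emph{strong} if it is adapted to the completed filtration of $B$.
\end{definition}

For regular $b$, the process $u^b$ is a solution in this sense.
Proposition \ref{prop3.3} below shows that for bounded measurable $f$ the
definition is equivalent to the usual one.

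\section{A priori estimates}\label{sec3}

In this section and the next we fix $\alpha\in(\alpha_H,0)$. Since
$\nu/H=1-\alpha_H$ and $1+H\alpha_H=\nu$, we can choose $\lambda<1/H$ so
close to $1/H$ that
\[
\theta:=\lambda\nu+\alpha-1>0,\qquad\mu:=1+\alpha/\lambda>\nu.
\]
To the frequency $2^j$ we attach the time scale $\tau_j=2^{-\lambda j}$.
Then
\begin{equation}\label{eq3.1}
2^{j(1-\alpha)}\tau_j^\nu=2^{-j\theta},\qquad
2^{-j\alpha}=\tau_j^{\mu-1},\qquad\tfrac12<\nu<\mu<1.
\end{equation}

\begin{lemma}\label{lem3.1}
Let $v\in\VV$, $u=v+B$ and $h\in\CC^\alpha$. For $j\ge0$ and
$r\in[\tau_j,T]$,
\[
|\BE_{r-\tau_j}h_j(u_r)|\le C\|h\|_\alpha(1+[v])2^{-j\theta}.
\]
\end{lemma}
\begin{proof}
The case $j=0$ is trivial. For $j\ge1$ put $s=r-\tau_j$ and write
$u_r=\xi+Z+R_{s,r}(v)$, where
\[
\xi=S_{s,r}v_s+\BE_sB_r,\qquad Z=B_r-\BE_sB_r.
\]
By (\ref{eq2.4}) and (\ref{eq3.1}), omitting $R_{s,r}(v)$ changes the
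conditional expectation by at most $C\|h\|_\alpha[v]2^{-j\theta}$. The
spectrum of $h_j$ lies in $\{2^{j-1}\le|\cdot|\le2^{j+1}\}$. Hence, for
every integer $M\ge1$, $h_j$ is the $M$-th derivative of a function
bounded by $C_M2^{-jM}\sup|h_j|$. Integrating by parts against the
density of $Z$ and using (H3) we get
\[
|\BE_sh_j(\xi+Z)|\le C_M(2^j\tau_j^H)^{-M}2^{-j\alpha}\|h\|_\alpha.
\]
Since $2^j\tau_j^H=2^{j(1-\lambda H)}$ and $\lambda H<1$, it suffices to
take $M$ large.
\end{proof}

\begin{lemma}\label{lem3.2}
Let $v,u,h$ be as in Lemma \ref{lem3.1}. Let $\xi$ be a process with
$\|\xi_r\|_1\le\Lambda$ for all $r$. Suppose that for all $s<r$ there is
an $\FF_s\otimes\BB$-measurable variable $\xi_{s,r}$ such that
$\|\xi_r-\xi_{s,r}\|_1\le\Lambda(r-s)^\nu$. Then
\[
\int_0^T|\BE\,\xi_rh_j(u_r)|\,dr
\le C\Lambda\|h\|_\alpha(1+[v])2^{-j\theta},\qquad j\ge0.
\]
\end{lemma}
\begin{proof}
The integral over $r<\tau_j$ is at most
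$\Lambda\|h\|_\alpha2^{-j\alpha}\tau_j$. For $r\ge\tau_j$ we replace
$\xi_r$ by $\xi_{r-\tau_j,r}$, at the cost
$\Lambda\|h\|_\alpha2^{-j\alpha}\tau_j^\nu$, and apply Lemma
\ref{lem3.1}. Both errors are admissible by (\ref{eq3.1}).
\end{proof}

\begin{proposition}\label{prop3.3}
Let $f$ be bounded and measurable, and let $v$ be a measurable adapted
process. Then $u=v+B$ is a solution with drift $f$ if and only if
$v=\II(f(u))$.
\end{proposition}
\begin{proof}
In both cases $v\in\VV$, by (\ref{eq2.5}). In view of Lemma
\ref{lem2.1}(ii), it is enough to show that $\pi(|f^{(n)}-f|)\to0$, where
$\pi(h)=\int_0^T\BE h(u_r)\,dr$. By Lemma \ref{lem3.2} with $\xi=1$,
\[
|\pi(h)-\pi(h^{(k)})|\le C(1+[v])2^{-k\theta}\sup|h|
\]
for regular $h$. The left-hand side is the absolute value of the integral
of $h$ against a finite signed measure. Therefore the bound extends to
all bounded measurable $h$. Take $h=|f^{(n)}-f|$. For each $(t,x)$ this
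function tends to $0$ boundedly and for almost every $a$ as $n\to\infty$.
Hence $\pi(h^{(k)})\to0$ for fixed $k$. Letting $k\to\infty$ completes
the proof.
\end{proof}

The next lemma is our substitute for the Duhamel formula. It uses neither
(L) nor (U).

\begin{lemma}\label{lem3.4}
Let $v\in\VV$, $u=v+B$, let $h$ be regular and let $y=\II(h(u))$. For an
integer $J\ge0$ put
\[
\Theta_J=\|h\|_\alpha\big(2^{-J\alpha}+2^{-J\theta}[v]\big).
\]
Then for every even $q\ge2$ and all $s<t$,
\[
\BE\big(|R_{s,t}(y)|^q\,\big|\,\FF_s\big)^{1/q}
\le C_q\Theta_J(t-s)^\mu\quad\mbox{a.s.}
\]
\end{lemma}
\begin{proof}
Let $\Lambda$ be the smallest constant such that the left-hand side is
at most $\Lambda(t-s)^\mu$ for all $s<t$. It is finite by (\ref{eq2.5}).
Fix $s<t$ and an event in $\FF_s$ of positive probability. In the rest of
the proof, expectations and norms are conditioned on this event. Put
$\delta=t-s$ and $z_r=R_{s,r}(y)$, so that
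$\|z_r\|_q\le\Lambda\delta^\mu$ for $r\in[s,t]$. By (\ref{eq2.2}) with
$\Phi(a)=a^q$ and Gronwall's lemma,
\begin{equation}\label{eq3.2}
\|z_t\|_q^q\le C_q\int_s^t\sum_j|\BE z_r^{q-1}h_j(u_r)|\,dr.
\end{equation}
If $j\le J$ or $\tau_j>r-s$, we bound $h_j$ by its supremum. By
(\ref{eq3.1}), the sum of these terms is at most
\[
C(\Lambda\delta^\mu)^{q-1}\|h\|_\alpha
\big(2^{-J\alpha}+(r-s)^{\mu-1}\big).
\]
For the remaining $j$ put
\[
\bar z=S_{r-\tau_j,r}y_{r-\tau_j}-S_{s,r}y_s=z_r-R_{r-\tau_j,r}(y).
\]
This variable is $\FF_{r-\tau_j}\otimes\BB$-measurable,
$\|\bar z\|_q\le2\Lambda\delta^\mu$, and by H\"older's inequality
\[
\BE|z_r^{q-1}-\bar z^{q-1}|
\le C_q(\Lambda\delta^\mu)^{q-2}\Lambda\tau_j^\mu.
\]
From this, (\ref{eq3.1}) and Lemma \ref{lem3.1} we obtain
\[
|\BE z_r^{q-1}h_j(u_r)|\le C_q(\Lambda\delta^\mu)^{q-1}\|h\|_\alpha
\big(\delta^{-\mu}\tau_j^{2\mu-1}+(1+[v])2^{-j\theta}\big).
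\]
Since $\mu>1/2$, the sum of $\tau_j^{2\mu-1}$ over $\tau_j\le\delta$ is
at most $C\delta^{2\mu-1}$. Therefore (\ref{eq3.2}) gives
$\|z_t\|_q^q\le C_q\Lambda^{q-1}\Theta_J\delta^{q\mu}$. As $s,t$ and the
event were arbitrary, $\Lambda^q\le C_q\Lambda^{q-1}\Theta_J$.
\end{proof}

\begin{corollary}\label{cor3.5}
Let $v\in\VV$, $u=v+B$, and let $h,\tilde h$ be regular. If
$[v]$, $\|h\|_\alpha$ and $\|\tilde h\|_\alpha$ are at most $N$, then
\[
\sup_{t\le T}\|\II(h(u))_t-\II(\tilde h(u))_t\|_2^2
\le C_N\|h-\tilde h\|_\alpha.
\]
\end{corollary}
\begin{proof}
Let $y=\II(h(u))$, $\tilde y=\II(\tilde h(u))$ and $\xi=y-\tilde y$. By
Lemma \ref{lem3.4}, $\xi$ satisfies the assumptions of Lemma \ref{lem3.2}
with $\xi_{s,r}=S_{s,r}y_s-S_{s,r}\tilde y_s$ and $\Lambda=C_N$. By
(\ref{eq2.2}),
$\|\xi_t\|_2^2\le C\int_0^T|\BE\,\xi_r(h-\tilde h)(u_r)|\,dr$. Now apply
Lemma \ref{lem3.2} to $h-\tilde h$ and sum over $j$.
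\end{proof}

\begin{proposition}\label{prop3.6}
Let $b$ be regular and $\eps\in\BR$. Then
$[v^{b,\eps}]\le C\sup|b|$. If \mbox{\rm(L)} or \mbox{\rm(U)} holds and
$\|b\|_\alpha\le N$, then $[v^{b,\eps}]\le C_N$.
\end{proposition}
\begin{proof}
The first assertion follows from (\ref{eq2.5}). In the second we may
assume that $\eps=0$, because $b(t,x,a+\eps t)$ has the same norm as $b$.
Write $v=v^b$, $u=u^b$, and define $\Theta_J$ with $h=b$. We will show
that for every $J$,
\begin{equation}\label{eq3.3}
[v]\le C(1+\Theta_J).
\end{equation}
This suffices: $[v]$ is finite, and we can choose $J$ so that
$CN2^{-J\theta}\le1/2$. Fix $s<t$ and put $\delta=t-s$.

Step 1. Assume (L). Then $R_{s,t}(v)=\sum_jI_j$ with
$I_j=\int_s^tS_{r,t}b_j(u_r)\,dr$. The operators $S_{r,t}$ are
contractions of $L^\infty$ and commute with conditional expectations. If
$j\le J$ or $\tau_j>\delta$, we use the bound
$|I_j|\le\|b\|_\alpha2^{-j\alpha}\delta$. For the other $j$, and for
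$r\ge s+\tau_j$, put
\[
\xi_r=S_{r,t}\big(b_j(u_r)-\BE_{r-\tau_j}b_j(u_r)\big).
\]
Then $|\xi_r|\le2\|b\|_\alpha\tau_j^{\mu-1}$, and
$\BE_s\xi_r\xi_{r'}=0$ when $|r-r'|\ge\tau_j$. Hence
\[
\BE_s\Big(\int_{s+\tau_j}^t\xi_r\,dr\Big)^2
\le C\|b\|_\alpha^2\tau_j^{2\mu-1}\delta.
\]
We bound the integral over $[s,s+\tau_j]$ trivially, and the conditional
means by Lemma \ref{lem3.1}. This gives
\[
(\BE_sI_j^2)^{1/2}\le C\|b\|_\alpha\big(\tau_j^{\mu-1/2}\delta^{1/2}
+\tau_j^\mu+(1+[v])2^{-j\theta}\delta\big).
\]
Summing over $j$ we get
$(\BE_s|R_{s,t}(v)|^2)^{1/2}\le C\Theta_J\delta^\mu$, which implies
(\ref{eq3.3}).

Step 2. Assume (U). Put $\eta=\mu-\nu$, and choose an even $q\ge2$ with
$\eta(q/2-1)\ge\beta$. We claim that for $r<t$ and $d=t-r$,
\begin{equation}\label{eq3.4}
|S_{r,t}\phi-S_{r,t}\psi|_\infty\le d+Cd^{-\eta}|\phi-\psi|_q.
\end{equation}
Indeed, let $\ell=d^{-\eta}|\phi-\psi|_q$, and let $\psi'-\psi$ be the
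truncation of $\phi-\psi$ at the levels $\pm\ell$. Then
$|S_{r,t}\psi'-S_{r,t}\psi|_\infty\le\ell$ by Lemma \ref{lem2.1}(ii), and
\[
|\phi-\psi'|_2\le\ell^{1-q/2}|\phi-\psi|_q^{q/2}
=d^{\eta(q/2-1)}|\phi-\psi|_q.
\]
Applying (U) to $\phi$ and $\psi'$ proves (\ref{eq3.4}).

Now let $r_k=t-2^{-k}\delta$ and $d_k=r_{k+1}-r_k=t-r_{k+1}$. By
(\ref{eq2.5}), $S_{r_k,t}v_{r_k}-v_t\to0$ in $L^\infty$. Therefore
\[
R_{s,t}(v)=\sum_{k\ge0}\big(S_{r_{k+1},t}v_{r_{k+1}}
-S_{r_{k+1},t}S_{r_k,r_{k+1}}v_{r_k}\big),
\]
and by (\ref{eq3.4}),
\[
|R_{s,t}(v)|_\infty\le\sum_{k\ge0}
\big(d_k+Cd_k^{-\eta}|R_{r_k,r_{k+1}}(v)|_q\big).
\]
By Lemma \ref{lem3.4}, the $L^2$ norm of the right-hand side conditioned
on $\FF_s$ is at most
$\sum_k(d_k+C\Theta_Jd_k^\nu)\le C(1+\Theta_J)\delta^\nu$. This proves
(\ref{eq3.3}).
\end{proof}

\section{Comparison of solutions}\label{sec4}

In this section we prove (\ref{eq1.6}) and deduce (\ref{eq1.4}) from it.
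Only (H1)--(H3) are used, and the constants may depend on a number
$N\ge1$ which appears in the statements. For $\delta\in(0,1)$ we put
\[
\chi_\delta(a)=\min(a^+/\delta,1)
=\frac1\delta\int_0^\delta\one_{\{a>k\}}\,dk,\qquad
\Phi_\delta(a)=\int_0^a\chi_\delta(a')\,da'.
\]
Note that $a\chi_\delta(a)\le2\Phi_\delta(a)$ and
$a^+\le\Phi_\delta(a)+\delta$.

\begin{lemma}\label{lem4.1}
Let $v,\tilde v\in\VV$ and $h\in\CC^\alpha$ be such that $[v]$,
$[\tilde v]$ and $\|h\|_\alpha$ are at most $N$. Fix $r\in(0,T]$, $j\ge0$
and real numbers $c\le\tilde c$, and put
\[
X=v_r+B_r+c,\qquad\tilde X=\tilde v_r+B_r+\tilde c,\qquad
W=X-\tilde X,
\]
\[
D=h_j(r,x,X)-h_j(r,x,\tilde X).
\]
Then for every $\delta\in(0,1)$,
\begin{equation}\label{eq4.1}
\BE\chi_\delta(W)D\le C2^{-j\theta}.
\end{equation}
If $\delta\le\tau_j^\nu$, then moreover
\begin{equation}\label{eq4.2}
\BE\chi_\delta(W)D\le C2^{-j\theta}\,\BE\chi_\delta(W).
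\end{equation}
\end{lemma}
\begin{proof}
Put $s=(r-\tau_j)^+$, $\ell=2N\tau_j^\nu$ and $L=2^{j(1-\alpha)}$. Then
$|D|\le CL|W|$, and $L\ell\le C2^{-j\theta}$ by (\ref{eq3.1}). For
$t\in[s,r]$ let
\[
M_t=S_{t,r}v_t-S_{t,r}\tilde v_t+c-\tilde c.
\]
The process $M$ is adapted, $M_r=W$, and
$W-M_t=R_{t,r}(v)-R_{t,r}(\tilde v)$. Hence
\begin{equation}\label{eq4.3}
\BE_t|W-M_t|\le\ell,\qquad t\in[s,r].
\end{equation}
By the $L^2$ bound in Lemma \ref{lem2.1}(ii), we also have
\begin{equation}\label{eq4.4}
\|M_{t'}-M_t\|_2\le C|t'-t|^\nu.
\end{equation}
If $s=0$, then $M_s=c-\tilde c\le0$. If $s>0$, then Lemma \ref{lem3.1}
applies to the translates of $h$. Thus in both cases
\begin{equation}\label{eq4.5}
|\BE_sD|\le C2^{-j\theta}\quad\mbox{on }\{M_s>0\}.
\end{equation}

Step 1. If $\chi_\delta(W)\ne\chi_\delta(M_s)$, then the segment joining
$W$ and $M_s$ meets $[0,\delta]$, so $|W|\le\delta+|W-M_s|$. Since
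$|\chi_\delta(W)-\chi_\delta(M_s)|\le\min(1,|W-M_s|/\delta)$, it follows
that
\[
|W|\,|\chi_\delta(W)-\chi_\delta(M_s)|\le2|W-M_s|.
\]
By (\ref{eq4.3}) and (\ref{eq4.5}),
\[
\BE\chi_\delta(W)D\le\BE[\chi_\delta(M_s)\BE_sD]+CL\ell
\le C2^{-j\theta},
\]
which is (\ref{eq4.1}).

To prove (\ref{eq4.2}) it suffices to show that
\begin{equation}\label{eq4.6}
\BE\,\one_{\{W>k\}}D\le C2^{-j\theta}\,\BP(W>k),\qquad0\le k\le\ell,
\end{equation}
and then to average over $k\in[0,\delta]$. Fix such a $k$. By
(\ref{eq4.3}) and Markov's inequality,
\begin{equation}\label{eq4.7}
\BP_t(W>k)\ge\tfrac12\quad\mbox{on }\{M_t\ge k+2\ell\},
\qquad t\in[s,r].
\end{equation}
We treat separately the set $\Xi=\{M_s\ge k+2\ell\}$ and its complement.

Step 2. On $\Xi\cap\{W\le k\}$ we have $|W|\le k+|W-M_s|$. Therefore on
$\Xi$, by (\ref{eq4.3}), (\ref{eq4.5}) and (\ref{eq4.7}),
\begin{align*}
\BE_s\one_{\{W>k\}}D&\le|\BE_sD|+CL\,\BE_s\one_{\{W\le k\}}|W|\\
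&\le C2^{-j\theta}\le2C2^{-j\theta}\,\BP_s(W>k).
\end{align*}

Step 3. On $\Xi^c$ we use only the bound $|D|\le CL|W|$. It is enough to
prove that
\begin{equation}\label{eq4.8}
\BE[W;\,W>k,\ \Xi^c]\le8\ell\,\BP(W>k).
\end{equation}
Let $s=t_0<\dots<t_n=r$ be equally spaced points, and let
$Y_n=\max_i|M_{t_i}-M_{t_{i-1}}|$. By (\ref{eq4.4}),
$\BE Y_n^2\le Cn^{1-2\nu}$, which tends to zero because $\nu>1/2$. Let
$\sigma$ be the first index $i$ such that $M_{t_i}\ge k+2\ell$, and let
$\sigma=\infty$ if there is none. Then $\Xi^c=\{\sigma\ge1\}$. On
$\{\sigma=\infty\}$ we have $W=M_{t_n}<3\ell$. On $\{\sigma=i\}$, where
$1\le i\le n$, we have
\[
W^+\le3\ell+Y_n+|W-M_{t_i}|.
\]
The set $\{\sigma=i\}$ belongs to $\FF_{t_i}\otimes\BB$. Hence, by
(\ref{eq4.3}) and (\ref{eq4.7}),
\begin{align*}
\BE[W^+;\sigma=i]&\le4\ell\,\BP(\sigma=i)+\BE[Y_n;\sigma=i]\\
&\le8\ell\,\BP(\sigma=i,\,W>k)+\BE[Y_n;\sigma=i].
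\end{align*}
Adding these bounds shows that the left-hand side of (\ref{eq4.8}) is at
most $8\ell\,\BP(W>k)+\BE Y_n$. Letting $n\to\infty$ gives (\ref{eq4.8}).
Together with Step 2 this proves (\ref{eq4.6}).
\end{proof}

\begin{proposition}\label{prop4.2}
Let $u=v+B$ be a solution with drift $f\in\CC^\alpha$, and let $b$ be
regular. Assume that $\|f\|_\alpha$, $\|b\|_\alpha$, $[v]$ and
$\sup_{|\eps|\le1}[v^{b,\eps}]$ are at most $N$. Put
$\kappa=\theta/(\lambda\nu)\in(0,1)$. There are constants $C_0,C_1$ such
that if $J\ge0$ is an integer with $\eps:=C_02^{-J\theta}\le1$, then for
all $\delta\in(0,1)$ and $t\le T$,
\[
\BE(u_t-u^{b,\eps}_t)^++\BE(u^{b,-\eps}_t-u_t)^+
\le C_1\exp\big(C_12^{J(1-\alpha)}\big)
\Big(\delta^\kappa+\frac{\|f-b\|_\alpha}\delta\Big).
\]
\end{proposition}
\begin{proof}
Let for the moment $\eps\in[0,1]$ be arbitrary. Write
$\tilde v=v^{b,\eps}$, $\tilde u=u^{b,\eps}$ and
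$W_t=u_t-\tilde u_t=v_t-\tilde v_t-\eps t$.

Step 1. We show that
\begin{align}\label{eq4.9}
\BE\Phi_\delta(W_t)&\le\int_0^t
\big(K\BE\Phi_\delta(W_r)-\eps\BE\chi_\delta(W_r)\big)\,dr\\
&\quad+\sum_{j\ge0}\int_0^t
\BE\chi_\delta(W_r)\big(f_j(u_r)-b_j(\tilde u_r)\big)\,dr.\nonumber
\end{align}
Let $y^n=\II(f^{(n)}(u))$ and $W^n_t=y^n_t-\tilde v_t-\eps t$. By Lemma
\ref{lem2.1}(i), (\ref{eq4.9}) holds with $W^n$ in place of $W$ and with
the terms $f_j$, $j>n$, omitted. By Lemma \ref{lem3.4} and
(\ref{eq2.4}), $\|R_{s,r}(y^n)\|_2\le C(r-s)^\nu$ uniformly in $n$.
Consequently, Lemma \ref{lem3.2} applies to $\xi=\chi_\delta(W^n)$, with
\[
\xi_{s,r}=\chi_\delta(S_{s,r}y^n_s-S_{s,r}\tilde v_s-\eps r),\qquad
\Lambda=C/\delta.
\]
Thus the term containing $f_j$ is bounded by $C2^{-j\theta}/\delta$,
uniformly in $n$. The series $\sum_jb_j$ converges absolutely and
uniformly. Since $\sup_r\|W^n_r-W_r\|_2\to0$, we may pass to the limit
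term by term, and (\ref{eq4.9}) follows.

Step 2. We write
\[
f_j(u_r)-b_j(\tilde u_r)=(f-b)_j(u_r)
+\big(b_j(u_r)-b_j(\tilde u_r)\big).
\]
Lemma \ref{lem3.2} also applies to $\xi=\chi_\delta(W)$ with
$\Lambda=C/\delta$. Hence the first summands contribute at most
$C\|f-b\|_\alpha/\delta$ to (\ref{eq4.9}).

We divide the second summands into three groups. For $j\le J$ we use
(\ref{eq2.4}) and $a\chi_\delta(a)\le2\Phi_\delta(a)$. These terms
contribute at most
\[
C2^{J(1-\alpha)}\int_0^t\BE\Phi_\delta(W_r)\,dr.
\]
For $j>J$ we use Lemma \ref{lem4.1} with $c=0$ and $\tilde c=\eps r$. If
$\tau_j^\nu<\delta$, then
$2^{-j\theta}=\tau_j^{\nu\kappa}<\delta^\kappa$, so by (\ref{eq4.1}) these
terms contribute at most $C\delta^\kappa$. By (\ref{eq4.2}), the
remaining terms contribute at most
\[
C_02^{-J\theta}\int_0^t\BE\chi_\delta(W_r)\,dr,
\]
where $C_0$ does not depend on $J$, $\delta$ or $\eps$. If
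$\eps=C_02^{-J\theta}$, this cancels the negative term in (\ref{eq4.9}).
We are left with
\[
\BE\Phi_\delta(W_t)\le C2^{J(1-\alpha)}\int_0^t\BE\Phi_\delta(W_r)\,dr
+C\Big(\delta^\kappa+\frac{\|f-b\|_\alpha}\delta\Big).
\]
Gronwall's lemma and $a^+\le\Phi_\delta(a)+\delta$ give the bound for
$\BE W_t^+$.

The process $u^{b,-\eps}_t-u_t=v^{b,-\eps}_t-v_t-\eps t$ is treated in
the same way, with the roles of the two solutions interchanged. Lemma
\ref{lem4.1} is then used with $c=-\eps r$ and $\tilde c=0$.
\end{proof}

Let $\varpi(a)=(\log(2+1/a))^{-\theta/(1-\alpha)}$ for $a>0$, and
$\varpi(0)=0$.

\begin{corollary}\label{cor4.3}
Under the assumptions of Proposition \ref{prop4.2},
\[
\sup_{t\le T}\|u_t-u^b_t\|_1\le C\varpi(\|f-b\|_\alpha).
\]
\end{corollary}
\begin{proof}
Since $u^{b,-\eps}\le u^b\le u^{b,\eps}$,
\[
|u-u^b|\le(u-u^{b,\eps})^++(u^{b,-\eps}-u)^+
+(u^{b,\eps}-u^{b,-\eps}).
\]
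Also $\|u^b_t-S_{0,t}\varphi\|_2\le NT^\nu+\|B_t\|_2\le C$. Let
$a\in(0,1)$ satisfy $a\ge\|f-b\|_\alpha$. By Propositions \ref{prop2.2}
and \ref{prop4.2} with $\delta=a^{1/2}$,
\[
\|u_t-u^b_t\|_1\le C2^{-J\theta}
+C\exp\big(C_12^{J(1-\alpha)}\big)a^{\kappa/2}
\]
whenever $C_02^{-J\theta}\le1$. If $a$ is small, we take the largest $J$
such that $C_12^{J(1-\alpha)}\le\frac\kappa4\log(1/a)$, and we obtain the
bound $C\varpi(a)$. If $\|f-b\|_\alpha$ is not small, we use
$\|u_t-u^b_t\|_1\le2NT^\nu$.
\end{proof}

\section{Existence and uniqueness of solutions}\label{sec5}

We can now prove the main result.

\begin{theorem}\label{th5.1}
Assume \mbox{\rm(H1)--(H3)}. Let $\varphi\in L^2$, $N>0$ and
$\alpha_H<\alpha'<\alpha\le0$. Let $\KK$ be one of the following sets of
drifts:
\begin{enumerate}
\item[\rm(i)] the set of measurable functions $f$ with $\sup|f|\le N$;
\item[\rm(ii)] the set of $f\in\CC^\alpha$ with $\|f\|_\alpha\le N$,
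provided that \mbox{\rm(L)} or \mbox{\rm(U)} holds.
\end{enumerate}
Then for every $f\in\KK$ there exists a strong solution $u$ with drift
$f$, and every solution with drift $f$ is a modification of $u$.
Moreover, there are $C,\gamma>0$ such that the solutions $u,\tilde u$
with drifts $f,\tilde f\in\KK$ satisfy
\begin{equation}\label{eq5.1}
\sup_{t\le T}\|u_t-\tilde u_t\|_1
\le C\big(\log(2+\|f-\tilde f\|_{\alpha'}^{-1})\big)^{-\gamma}.
\end{equation}
In case \mbox{\rm(i)}, $u-B$ is the unique adapted solution of the
equation $v=\II(f(v+B))$.
\end{theorem}
\begin{proof}
We use the results of Sections \ref{sec3} and \ref{sec4} with $\alpha'$
in place of $\alpha$. Put $u^n=u^{f^{(n)}}$ and $v^n=u^n-B$. In both
cases $\|f-f^{(n)}\|_{\alpha'}\to0$ by (\ref{eq2.4}), and by Proposition
\ref{prop3.6},
\begin{equation}\label{eq5.2}
\sup_n\Big(\|f^{(n)}\|_{\alpha'}
+\sup_{|\eps|\le1}[v^{f^{(n)},\eps}]\Big)\le C_N.
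\end{equation}

Step 1. Let $u=v+B$ be any solution with drift $f$. Corollary
\ref{cor4.3} with $b=f^{(n)}$ applies, with a constant which depends on
$[v]$ but not on $n$. Hence $u^n_t\to u_t$ in $L^1(\Omega\times E)$ for
every $t$. This proves uniqueness.

Step 2. Since $u^k$ is a solution with drift $f^{(k)}$, Corollary
\ref{cor4.3} and (\ref{eq5.2}) give
\[
\sup_{t\le T}\|v^k_t-v^n_t\|_1
\le C\varpi(\|f^{(k)}-f^{(n)}\|_{\alpha'}).
\]
By Lemma \ref{lem3.4}, $\|v^n_t-S_{0,t}\varphi\|_4$ is bounded uniformly
in $n$ and $t$. By interpolation, $v^n$ converges in
$C([0,T];L^2(\Omega\times E))$ to a process $v$, which is adapted to the
completed filtration of $B$. By Lemma \ref{lem2.1}(ii),
$R_{s,t}(v^n)\to R_{s,t}(v)$ in $L^2(\Omega\times E)$. Hence
$[v]\le C_N$ and $v\in\VV$.

Put $u=v+B$. Since $v^k=\II(f^{(k)}(u^k))$, Corollary \ref{cor3.5} yields
\[
\sup_{t\le T}\|\II(f^{(n)}(u^k))_t-v^k_t\|_2^2
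\le C\|f^{(n)}-f^{(k)}\|_{\alpha'}.
\]
Let $k\to\infty$. As $f^{(n)}$ is regular, Lemma \ref{lem2.1}(ii) shows
that
\[
\sup_{t\le T}\|\II(f^{(n)}(u))_t-v_t\|_2^2
\le C\|f^{(n)}-f\|_{\alpha'}.
\]
The right-hand side tends to zero, so $u$ is a solution.

Step 3. We apply Corollary \ref{cor4.3} to $u$ and $b=\tilde f^{(n)}$,
and let $n\to\infty$. The constant depends only on $N$, because
$[v]\le C_N$. This gives (\ref{eq5.1}). The last assertion follows from
Proposition \ref{prop3.3}.
\end{proof}

\begin{remark}\label{rem5.2}
The cut-off $f^{(n)}$ plays no special role. By Corollary \ref{cor3.5},
in the definition of a solution it can be replaced by any sequence of
regular drifts $b^n$ which converges to $f$ in $\CC^{\alpha'}$. By
(\ref{eq5.1}), if the $b^n$ belong to a set $\KK$ as in the theorem, then
$u^{b^n}$ converges to $u$.
\end{remark}

\begin{remark}\label{rem5.3}
Assume (L), and add to (\ref{eq1.1}) a further additive noise $B'$ which
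is independent of $B$. Suppose that its stochastic convolution $Z$ is a
measurable random field. Subtracting $Z$ from $u$ replaces the drift by
$f(t,x,a+Z_t(x))$, which has the same norm as $f$. Thus Theorem
\ref{th5.1} applies conditionally on $B'$. In particular, this covers
trace class $Q$-Wiener processes on $L^2$ for which the range of
$Q^{1/2}$ contains the constants.
\end{remark}

\section{Examples}\label{sec6}

In this section we check our hypotheses for linear and nonlinear
Dirichlet forms, and we show that the exponent $\alpha_H$ cannot be
lowered.

\subsection{Linear operators}

\begin{example}\label{ex6.1}
Let $S_{s,t}$ be a strongly continuous evolution family of positive
linear operators on $L^2$ such that
\begin{equation}\label{eq6.1}
S_{s,t}1\le1,\qquad
\int_ES_{s,t}\phi\,dm\le e^{K(t-s)}\int_E\phi\,dm\quad
\mbox{for }\phi\ge0.
\end{equation}
Define solutions by the formula in (L). Then (H1) is clear. Let
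$w,G,\Phi$ be as in (H2), and let $(t_i)$ be a partition of $[s,t]$. By
Jensen's inequality, $\Phi(S_{t_i,t_{i+1}}w_{t_i})\le
S_{t_i,t_{i+1}}\Phi(w_{t_i})$. By convexity and (\ref{eq6.1}),
\begin{align*}
\int_E\Phi(w_{t_{i+1}})\,dm
&\le e^{K(t_{i+1}-t_i)}\int_E\Phi(w_{t_i})\,dm\\
&\quad+\int_{t_i}^{t_{i+1}}\!\!\int_E
\Phi'(w_{t_{i+1}})\,S_{r,t_{i+1}}G_r\,dm\,dr.
\end{align*}
Summing and refining the partition gives (H2).

For the families of Dirichlet forms considered in \cite{KR}, both the
evolution operators and their adjoints are sub-Markovian. So
(\ref{eq6.1}) holds whenever the reference measure is finite and
normalized.

If the form does not depend on time, its reference measure $m_0$ may be
infinite. Let $P_t$ be the semigroup of the form and $\hat G_1$ the dual
resolvent. Take a bounded strictly positive $\rho\in L^1(E;m_0)$, and let
$m$ be the normalization of $\hat G_1\rho\cdot m_0$. The function
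$\hat G_1\rho$ is bounded, integrable and strictly positive a.e., and
$\hat P_t\hat G_1\rho\le e^t\hat G_1\rho$. Therefore $P_t$ extends to a
strongly continuous semigroup on $L^2(E;m)$, and $S_{s,t}=P_{t-s}$
satisfies (\ref{eq6.1}).

Thus both parts of Theorem \ref{th5.1} apply to the generator of every
Dirichlet form. Examples are $\Delta$, $-(-\Delta)^{\sigma}$ with
$0<\sigma<1$, and divergence form operators with measurable coefficients
on $\BR^d$, as well as Laplacians on graphs and fractals.
\end{example}

\subsection{Nonlinear Dirichlet forms}

\begin{example}\label{ex6.2}
Let $\EE:L^2\to[0,\infty]$ be convex and lower semicontinuous, with dense
domain. Assume that
\begin{equation}\label{eq6.2}
\EE(\phi-g(\phi-\psi))+\EE(\psi+g(\phi-\psi))\le\EE(\phi)+\EE(\psi)
\end{equation}
for every $C^1$ function $g$ with $g(0)=0$ and $0\le g'\le1$. This is the
contraction property of nonlinear Dirichlet forms (see \cite{BeC,CiG}).
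Let $A=-\partial\EE$. By \cite[Theorem 3.6]{Br}, problem (\ref{eq2.1})
has a unique solution $y\in C([s,T];L^2)$ which is locally absolutely
continuous on $(s,T]$ and satisfies $F-\partial_ty\in\partial\EE(y)$ for
a.e. $t$. So (H1) holds.

If $\zeta\in\partial\EE(\phi)$ and $\zeta'\in\partial\EE(\psi)$, then
(\ref{eq6.2}) and the definition of the subdifferential give
\[
\int_E(\zeta-\zeta')g(\phi-\psi)\,dm\ge0.
\]
By scaling and approximation this holds for $g=\Phi'$, and (H2) follows
by the chain rule.

Let $E\subset\BR^d$ be a bounded Lipschitz domain with normalized
Lebesgue measure, and let $1\le p<\infty$ and $0<\sigma<1$. By convexity,
(\ref{eq6.2}) holds on Lipschitz functions for the functionals
\[
\frac1p\int_E|\nabla\phi|^p\,dm,\qquad
\frac1p\int_E\int_E\frac{|\phi(x)-\phi(x')|^p}{|x-x'|^{d+\sigma p}}
\,m(dx)\,m(dx'),
\]
and for $\int_E(1+|\nabla\phi|^2)^{1/2}\,dm$. It passes to their lower
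semicontinuous envelopes in $L^2$. These envelopes are unchanged by
adding constants. Thus Theorem \ref{th5.1}(i) applies to (\ref{eq1.1})
with the $p$-Laplacian, the total variation flow ($p=1$), the fractional
$p$-Laplacian and the minimal surface operator, each with its natural
boundary condition.
\end{example}

Estimates of the type (U) are well known (see, e.g., \cite{CoH}). We give
a short proof, by De Giorgi's method, of the version that we need.

\begin{proposition}\label{prop6.3}
If $p\ge2$, then the $p$-Laplacian and the fractional $p$-Laplacian of
Example \ref{ex6.2} satisfy \mbox{\rm(U)}. Consequently, for these
operators \mbox{\rm(\ref{eq1.1})} has a unique solution, which is strong,
for every $f\in\CC^\alpha$ with $\alpha>\alpha_H$.
\end{proposition}
\begin{proof}
Here constants may also depend on $E,p,\sigma$. Let
$\zeta\in\partial\EE(\phi)$, $\zeta'\in\partial\EE(\psi)$, $k\ge0$ and
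$z=(\phi-\psi-k)^+$. The inequality
$(|a|^{p-2}a-|a'|^{p-2}a')\cdot(a-a')\ge c|a-a'|^p$ implies that
$\int_E(\zeta-\zeta')z\,dm\ge c\,\EE(z)$. By Sobolev's inequality there
is a finite $q>p$ such that
\begin{equation}\label{eq6.3}
|z|_q^p\le C\Big(\int_E(\zeta-\zeta')z\,dm+|z|_2^p\Big).
\end{equation}
Now let $\phi,\psi\in L^2$ and $\Lambda\ge1$, and put
\[
w_t=\Lambda^{-1}(S_{0,t}\phi-S_{0,t}\psi),\qquad
I(k,t)=|(w_t-k)^+|_2^2.
\]
The function $I$ is nonincreasing in both variables. Suppose that
$I(0,0)\le1$. Since $\Lambda^{2-p}\le1$, (\ref{eq6.3}) gives
$|(w_t-k)^+|_q^p\le C(-\partial_tI+I)(k,t)$ for a.e. $t$. Therefore every
interval $[t,t+h]\subset[0,T]$ contains a time $t'$ such that
$|(w_{t'}-k)^+|_q^p\le CI(k,t)/h$. By the inequalities of H\"older and
Chebyshev at the time $t'$,
\[
I(k+h,t+h)\le C\Big(\frac{I(k,t)}h\Big)^{2/p}
\Big(\frac{I(k,t)}{h^2}\Big)^{1-2/q}\le Ch^{-3}I(k,t)^{1+\eta},
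\]
where $\eta=2/p-2/q>0$. Fix $\delta\in(0,T]$, and let
$I_n=I(a_n,a_n)$ with $a_n=\delta(1-2^{-n})$. Then
$I_{n+1}\le C8^n\delta^{-3}I_n^{1+\eta}$. There is $c>0$ such that
$I_0\le c\,\delta^{3/\eta}$ implies both $I_0\le1$ and $I_n\to0$, and
hence $w_\delta\le\delta$. This condition is met for
\[
\Lambda=1+c^{-1/2}\delta^{-3/(2\eta)}|\phi-\psi|_2.
\]
Interchanging $\phi$ and $\psi$ we conclude that
$|S_{0,\delta}\phi-S_{0,\delta}\psi|_\infty\le\Lambda\delta$. Since the
operator does not depend on time, this is (U).
\end{proof}

\subsection{Optimality of the exponent}

The following example is independent of $x$. It therefore applies to
every conservative operator with $A_t0=0$, and in particular to the
$p$-Laplacian.

\begin{proposition}\label{prop6.4}
Let $A_t=0$, $\varphi=0$, and let $B$ be a standard fractional Brownian
motion. The regular drifts
\[
b^n(t,a)=n^{-\alpha_H}\cos(na+n^{1/H}t)
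\]
tend to $0$ in $\CC^\alpha$ for every $\alpha<\alpha_H$. However,
$\BE v^{b^n}_t\to-c_Ht$ for some $c_H>0$. Thus $u^{b^n}_t$ does not
converge in $L^1$ to $B_t$, which is the solution with drift $0$.
\end{proposition}
\begin{proof}
Clearly $\|b^n\|_\alpha\le Cn^{\alpha-\alpha_H}$. Put
$\eps=n^{\alpha_H}$, so that $n^{1/H}=n\eps^{-2}$. By self-similarity,
$v^{b^n}_t$ has the law of $n^{-1}V_{n\eps^{-2}t}$, where
\[
\dot V_r=\eps\cos(V_r+B_r+r),\qquad V_0=0.
\]
Let $\tau=\eps^{-1/4}$ and $r\ge\tau$. For $s\in[r-\tau,r]$ put
$Y_s=V_{r-\tau}+B_s+s$. Since $|V_s-V_{r-\tau}|\le\eps\tau$, Taylor's
formula gives
\begin{align*}
\cos(V_r+B_r+r)&=\cos Y_r
-\eps\int_{r-\tau}^r\sin Y_r\cos Y_s\,ds+O(\eps^2\tau^2)\\
&=\cos Y_r-\frac\eps2\int_{r-\tau}^r
\big(\sin(Y_r+Y_s)+\sin(Y_r-Y_s)\big)\,ds+O(\eps^{3/2}).
\end{align*}
We use the Mandelbrot--Van Ness representation \cite{MVN}. In it, $B_s$
is the sum of a variable determined by the past before $r-\tau$ and of a
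fixed multiple of the Wiener integral of $(s-\cdot)^{H-1/2}$ over
$[r-\tau,s]$. These kernels are positive. Hence, given that past, both
$Y_r$ and $Y_r+Y_s$ are Gaussian with variance at least $c\tau^{2H}$.
Therefore $\BE\cos Y_r$ and $\BE\sin(Y_r+Y_s)$ are
$O(\exp(-c\tau^{2H}/2))$. On the other hand, $Y_r-Y_s=B_r-B_s+r-s$, so
\[
\BE\sin(Y_r-Y_s)=e^{-(r-s)^{2H}/2}\sin(r-s).
\]
It follows that $\BE\dot V_r=-\eps^2(c_H+o(1))$ uniformly in $r\ge\tau$,
where
\[
c_H=\frac12\int_0^\infty e^{-s^{2H}/2}\sin s\,ds.
\]
This number is positive because $e^{-s^{2H}/2}$ is strictly decreasing.
Since $|V_\tau|\le\eps\tau\le1$, integrating up to the time
$n\eps^{-2}t$ gives the result.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABGS}
L. Anzeletti, O. Butkovsky, M. Gerencs\'er and A. Shaposhnikov,
{\em Uniqueness for stochastic differential equations in Hilbert spaces
with irregular drift}, arXiv:2512.25003.

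\bibitem{ABLM}
S. Athreya, O. Butkovsky, K. L\^e and L. Mytnik, {\em Well-posedness of
stochastic heat equation with distributional drift and skew stochastic
heat equation}, Comm. Pure Appl. Math. {\bf 77} (2024).

\bibitem{BCD}
H. Bahouri, J.-Y. Chemin and R. Danchin, {\em Fourier Analysis and
Nonlinear Partial Differential Equations}, Springer, Heidelberg, 2011.

\bibitem{BGP}
V. Bally, I. Gy\"ongy and E. Pardoux, {\em White noise driven parabolic
SPDEs with measurable drift}, J. Funct. Anal. {\bf 120} (1994), 484--510.

\bibitem{BC}
R.F. Bass and Z.-Q. Chen, {\em Stochastic differential equations for
Dirichlet processes}, Probab. Theory Related Fields {\bf 121} (2001),
422--446.

\bibitem{BW1}
F. Bechtold and J. Wichmann, {\em A pathwise regularization by noise
phenomenon for the evolutionary $p$-Laplace equation}, J. Evol. Equ.
{\bf 23} (2023).

\bibitem{BW2}
F. Bechtold and J. Wichmann, {\em On Young regimes for locally monotone
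SPDEs}, arXiv preprint.

\bibitem{BeC}
Ph. B\'enilan and M.G. Crandall, {\em Completely accretive operators},
in: Semigroup Theory and Evolution Equations, Dekker, New York, 1991,
41--75.

\bibitem{Br}
H. Brezis, {\em Op\'erateurs maximaux monotones et semi-groupes de
contractions dans les espaces de Hilbert}, North-Holland, Amsterdam, 1973.

\bibitem{BM}
O. Butkovsky and L. Mytnik, {\em Weak uniqueness for singular stochastic
equations}, arXiv:2405.13780.

\bibitem{CG}
R. Catellier and M. Gubinelli, {\em Averaging along irregular curves and
regularisation of ODEs}, Stochastic Process. Appl. {\bf 126} (2016),
2323--2366.

\bibitem{CH}
R. Catellier and F.A. Harang, {\em Pathwise regularization of the
stochastic heat equation with multiplicative noise through irregular
perturbation}, Ann. Inst. Henri Poincar\'e Probab. Stat. {\bf 59} (2023).

\bibitem{CiG}
F. Cipriani and G. Grillo, {\em Nonlinear Markov semigroups, nonlinear
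Dirichlet forms and applications to minimal surfaces}, J. Reine Angew.
Math. {\bf 562} (2003), 201--235.

\bibitem{CoH}
T. Coulhon and D. Hauer, {\em Regularisation effects of nonlinear
semigroups}, arXiv preprint (2016).

\bibitem{DFPR}
G. Da Prato, F. Flandoli, E. Priola and M. R\"ockner, {\em Strong
uniqueness for stochastic evolution equations in Hilbert spaces perturbed
by a bounded measurable drift}, Ann. Probab. {\bf 41} (2013), 3306--3344.

\bibitem{DHL}
K. Dareiotis, T. Holland and K. L\^e, {\em Regularisation by
multiplicative noise for reaction-diffusion equations}, arXiv:2409.11130.

\bibitem{DR}
A. Debussche and M. Romito, {\em Existence of densities for the 3D
Navier--Stokes equations driven by Gaussian noise}, Probab. Theory
Related Fields {\bf 158} (2014), 575--596.

\bibitem{FP}
N. Fournier and J. Printems, {\em Absolute continuity for some
one-dimensional processes}, Bernoulli {\bf 16} (2010), 343--360.

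\bibitem{GG}
L. Galeati and M. Gerencs\'er, {\em Solution theory of fractional SDEs in
complete subcritical regimes}, Forum Math. Sigma {\bf 13} (2025).

\bibitem{GP}
I. Gy\"ongy and E. Pardoux, {\em On the regularization effect of
space-time white noise on quasi-linear parabolic partial differential
equations}, Probab. Theory Related Fields {\bf 97} (1993), 211--229.

\bibitem{HR}
E. Hess-Childs and K. Rowan, {\em Sharp pathwise nonuniqueness for
additive SDEs}, arXiv:2604.23883.

\bibitem{KR}
T. Klimsiak and A. Rozkosz, {\em Nonlinear parabolic SPDEs involving
Dirichlet operators}, arXiv preprint (2016).

\bibitem{Le}
K. L\^e, {\em A stochastic sewing lemma and applications}, Electron. J.
Probab. {\bf 25} (2020), No. 38.

\bibitem{MVN}
B.B. Mandelbrot and J.W. Van Ness, {\em Fractional Brownian motions,
fractional noises and applications}, SIAM Rev. {\bf 10} (1968), 422--437.

\bibitem{NVV}
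I. Norros, E. Valkeila and J. Virtamo, {\em An elementary approach to a
Girsanov formula and other analytical results on fractional Brownian
motions}, Bernoulli {\bf 5} (1999), 571--587.

\bibitem{Pi}
L.D. Pitt, {\em Local times for Gaussian vector fields}, Indiana Univ.
Math. J. {\bf 27} (1978), 309--330.

\bibitem{SM}
E. S\"onmez and Yu. Mishura, {\em Strong uniqueness for fractional
stochastic differential equations with sign drift}, arXiv:2610.30889.

\bibitem{SY}
P.E. Souganidis and N.K. Yip, {\em Uniqueness of motion by mean curvature
perturbed by stochastic noise}, Ann. Inst. H. Poincar\'e Anal. Non
Lin\'eaire {\bf 21} (2004), 1--23.

\bibitem{Ve}
A.Yu. Veretennikov, {\em On strong solutions and explicit formulas for
solutions of stochastic integral equations}, Math. USSR-Sb. {\bf 39}
(1981), 387--403.

\bibitem{YW}
T. Yamada and S. Watanabe, {\em On the uniqueness of solutions of
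stochastic differential equations}, J. Math. Kyoto Univ. {\bf 11} (1971),
155--167.

\bibitem{Zv}
A.K. Zvonkin, {\em A transformation of the phase space of a diffusion
process that removes the drift}, Math. USSR-Sb. {\bf 22} (1974), 129--149.

\end{thebibliography}
\end{document}
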